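\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Door}{\mathrm{Door}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\pn}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{The Directed Spanning Forest: a transition in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
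For $p\in[1,\infty]$, the $\ell^p$ \emph{directed spanning forest} (DSF) links each point of a homogeneous Poisson point process on $\R^d$ to the nearest point with a larger last coordinate. Garcia-Sanchez showed, for $p\in\{1,2,\infty\}$, that it is connected if and only if $d\leq3$. We prove that this is the first of an infinite sequence of transitions. Call two trees adjacent when they come within a fixed distance of each other. For all $d\geq4$ and $p\in[1,\infty]$, the resulting \emph{component graph} has diameter $\lfloor d/4\rfloor$ almost surely. More generally, we determine exactly which finite patterns of contacts occur at every tuple of trees, critical cases included, and the answer changes each time the dimension increases by one. We also prove that the trees are indistinguishable by invariant properties, and that for $d\geq8$ the component graph has no nontrivial automorphism and no deterministic isomorphism type. The main tool is an inequality for disjoint paths of the DSF, which replaces the van den Berg--Kesten inequality in this dependent model.
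\end{abstract}

\section{Introduction}

Let $\N$ be a Poisson point process of unit intensity on $\R^d$, and let $\|\cdot\|$ be the $\ell^p$ norm, with $p\in[1,\infty]$. For $z\in\R^d$, write $\Psi(z)$ for the point of $\N$ nearest to $z$ among those whose $e_d$ coordinate exceeds that of $z$. The $\ell^p$ \emph{Directed Spanning Forest} (DSF) is the graph on $\N$ with edges $(z,\Psi(z))$. Its components are infinite trees. Two vertices lie in the same tree exactly when their \emph{trajectories} $z,\Psi(z),\Psi^2(z),\dots$ \emph{coalesce}. In high dimensions there are many trees, and we ask: \emph{how are they arranged with respect to one another?}

The model is due to Baccelli and Bordenave \cite{BB}. In the Euclidean plane, Coupier and Tran \cite{CT} proved that it is a single tree, and Coupier, Saha, Sarkar and Tran \cite{CSST} that it scales to the Brownian web. Garcia-Sanchez \cite{GS} went beyond the plane: for $p\in\{1,2,\infty\}$, there is one tree if $d\leq3$ and there are infinitely many if $d\geq4$. The same dichotomy was known for other drainage networks \cite{FLT,GRS,RSS}. These results make no distinction between the dimensions $d\geq4$.

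Much more is known for the uniform spanning forest (USF) of $\Z^d$. Pemantle \cite{Pem} proved that it is connected if and only if $d\leq4$. Benjamini, Kesten, Peres and Schramm \cite{BKPS} then found a new transition every four dimensions, and Hutchcroft and Peres \cite{HP} one in every dimension. Distances between trees have also been studied for the USF of a lattice with a drift \cite{MD}. This theory rests on Wilson's algorithm, which builds the forest from independent random walks. We develop the corresponding theory for the DSF, where no such construction is available.\\

Fix $d\geq4$, $p\in[1,\infty]$ and $r>0$. Finitely many distinct trees are \emph{in contact} if one can pick a vertex in each of them with pairwise distances at most $r$. The \emph{component graph} $\G$ has the trees as vertices, two of them being adjacent when they are in contact.

\begin{Theorem}\label{thm_diameter}
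Almost surely, $\G$ is infinite and has diameter $\lfloor d/4\rfloor$.
\end{Theorem}

Thus any two trees touch when $4\leq d\leq7$, one intermediate tree may be needed when $8\leq d\leq11$, and so on. For $d\leq3$ the formula gives $0$, in agreement with \cite{GS}.

The diameter is a special case of our main result. A \emph{pattern} $H=(V_\partial,V_\circ,E)$ consists of disjoint finite sets of \emph{boundary} and \emph{interior} vertices, and of a finite family $E$ of subsets of $V_\partial\cup V_\circ$ of size at least two, called \emph{edges}. We say that $H$ is \emph{realized} at distinct trees $(T_v)_{v\in V_\partial}$ if there are trees $(T_v)_{v\in V_\circ}$ such that all the $T_v$ are distinct and $(T_v)_{v\in e}$ are in contact for each $e\in E$. It is \emph{ubiquitous} if it is realized at every tuple of distinct trees. For $A\subset E$, let $V(A)$ be the union of the edges in $A$, let $V_\circ(A)\coloneqq V(A)\cap V_\circ$, and set
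\begin{equation}\label{eq_eta}
f(A)\coloneqq(d-3)|V(A)|-(d+1),\qquad
\eta(A)\coloneqq\min_\pi\sum_{A'\in\pi}f(A')-(d-3)|V_\circ(A)|,
\end{equation}
where $\pi$ ranges over the partitions of $A$. In particular $\eta(\emptyset)=0$.

\begin{Theorem}\label{thm_patterns}
If $\eta(A)\leq0$ for all $A\subset E$, then $H$ is almost surely ubiquitous. Otherwise it is almost surely not ubiquitous. For every $d\geq4$, some pattern is ubiquitous in dimension $d$ and in no higher dimension. When $d\geq7$, this pattern can be taken to be an ordinary finite tree.
\end{Theorem}

In particular, for $d\geq8$ the dimension can be read from the abstract graph $\G$. The notion of ubiquity and the form of the criterion are those of \cite{HP}, where the term is \emph{faithful} ubiquity. Theorem~\ref{thm_patterns} says that the DSF of $\R^d$ obeys the criterion of the USF of $\Z^{d+1}$.

The shift by one has a simple explanation. Trajectories are diffusive, so the natural boxes have width $R$, height $R^2$ and volume $R^{d+1}$. Two typical points of such a box lie in the same tree with probability of order $R^{-(d-3)}$. Choosing a place for each contact and paying for each connection, one expects $R^{-\eta(E)}$ realizations at scale $R$. The partitions in \eqref{eq_eta} account for contacts that happen at the same place.

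Our last two results concern symmetry. An \emph{invariant property of trees} is a measurable property of pairs $(\N,z)$ with $z\in\N$, which is invariant under translations and depends on $z$ only through its tree.

\begin{Theorem}\label{thm_indist}
An invariant property of trees holds almost surely for all trees, or almost surely for none.
\end{Theorem}

\begin{Theorem}\label{thm_rigid}
If $d\geq8$, then $\G$ almost surely has no nontrivial automorphism. Moreover, for each fixed graph, the probability that $\G$ is isomorphic to it is zero.
\end{Theorem}

So $\G$ is the infinite complete graph for $4\leq d\leq7$, and loses all symmetry at $d=8$. Indistinguishability goes back to Lyons and Schramm \cite{LS}, and was proved for the USF in \cite{HN,Tim}. Baccelli and Khezeli \cite{BK} recently obtained it for drainage networks whose trajectories are Markov chains, which those of the DSF are not. The analogue of Theorem~\ref{thm_rigid} for the USF was conjectured in \cite[Section 6.2]{HP}.

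The difficulty is that all these results require estimates, accurate up to constants, for rare events involving many trajectories. Nearby trajectories share empty half-balls, so they interact even when they do not coalesce. One can couple them with independent trajectories as long as they stay far apart, as in \cite{GS}, but that coupling fails with a probability much larger than the ones we need. We overcome this with Theorem~\ref{thm_disjoint}, which bounds the probability of any number of disjoint connections by a product of heat kernels.

\subsection*{Structure of the paper and strategy of the proofs}

In Section~\ref{section_renewal}, we construct a renewal decomposition that turns $k$ trajectories into a Markov chain on a lattice. We show that, unless two trajectories coalesce, this chain stays very close to a random walk. In Section~\ref{section_transition}, a recursion over scales upgrades this coarse comparison to pointwise bounds on transition probabilities. In Section~\ref{section_connection}, we deduce the inequality for disjoint paths.

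Theorems~\ref{thm_diameter} and \ref{thm_patterns} follow from a second moment argument in Section~\ref{section_low} and a first moment argument in Section~\ref{section_high}. In Section~\ref{section_indist}, we prove a mixing property along trees, which gives Theorem~\ref{thm_indist}. Finally, in Section~\ref{section_rigid}, we show that for $d\geq8$ a finite set of trees generates $\G$, and we derive Theorem~\ref{thm_rigid} by deleting a remote contact. No earlier result on the DSF is used in the proofs.

\section{Renewal decomposition}\label{section_renewal}

In this section, we define joint renewals and compare them with a random walk. The idea of renewing trajectories by prescribing $\N$ just above them comes from \cite{CSST}, and the comparison with independent environments from \cite{RSS,GS}. Our construction does not use history sets, and its renewals occur at lattice points.

Throughout the paper,
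\[n\coloneqq d-1,\qquad a\coloneqq d-3,\qquad D\coloneqq d+1.\]
We write $z=(x(z),t(z))\in\R^n\times\R$ and call $t(z)$ the \emph{height} of $z$. The sup norm is $|\cdot|$, so that $|z|\leq\|z\|\leq d|z|$. The open $\ell^p$ ball is $B(z,\rho)$, and $B^+(z,\rho)$ is its part strictly above $z$. For $u\in\R^d$, $T(u)$ is the tree containing $\Psi(u)$. Constants $c,C>0$ may change from line to line. They may depend on $d,p,r$, on the number of trajectories and on the pattern. We write $O(m^{-\infty})$ for a quantity bounded by $C_\alpha m^{-\alpha}$ for every $\alpha>0$.

\subsection{Joint renewal events}

Let $\F_s$ be generated by the points of $\N$ of height at most $s$. The step from $v$ \emph{explores} the points $y$ with $t(y)>t(v)$ and $\|y-v\|\leq\|\Psi(v)-v\|$. It thus explores up to the height
\[\tp(v)\coloneqq t(v)+\|\Psi(v)-v\|.\]
For a trajectory started at or below level $s$, the \emph{front at level $s$} is its first point $v$ with $\tp(v)>s$. The front has height at most $s$, and it is $\F_s$-measurable if the starting point is.

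For $z\in\Z^d$, let $\Door(z)$ be the event that $B^+(z,1/2)$ contains exactly one point of $\N$, and that this \emph{door point} lies in $B(z,1/10)$. Doors at distinct sites are independent. A trajectory \emph{renews at $z$} if $\Door(z)$ occurs, its front $v$ at level $t(z)$ lies in $B(z,1/10)$, and no point of $\N\cap B(z,1/2)$ has height in $(t(v),t(z)]$. In that case $\Psi(v)=\Psi(z)$ is the door point.

A \emph{configuration} is a tuple $q=(q_1,\dots,q_k)$ of distinct points of $\Z^n$. We set $\sep(q)\coloneqq\min_{i\neq l}|q_i-q_l|$, which is infinite if $k=1$. We say that $k$ trajectories \emph{renew jointly at $(q,t)$} if the $i$-th one renews at $(q_i,t)$ for each $i$. Let $\P_q$ be the law of $\N$ conditioned on the doors at the sites $(q_i,0)$, so that $\P_q\leq C\P$.

For $\F_t$-measurable starting points, a joint renewal at $(q,t)$ is the intersection of an event of $\F_t$ with $k$ doors. This gives the \emph{renewal property}: given the renewal and any further event of $\F_t$, the process above level $t$ is distributed as under $\P_q$, shifted by $te_d$, and the trajectories continue as those started from the points $(q_i,t)$. Note that renewals at lower levels are $\F_t$-measurable.

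We will often \emph{guide} trajectories along prescribed curves. Consider finitely many polygonal arcs in a slab $\{s<t\leq s'\}$ with $s'\in\Z$, along which the height is strictly increasing. Assume that any two arcs are disjoint or coincide from their first common point on, and that each ends with a vertical segment of length $1/2$ at a site $z\in\Z^d$ of height $s'$. Put marks along the arcs with spacing between $\epsilon/2$ and $\epsilon$, the last one at $z-e_d/20$. Require that $\N$ has exactly one point within $\epsilon^2$ of each mark, that it has no other point in the slab within distance $2$ of the arcs, and that the doors at the endpoints occur.

For small $\epsilon$, each of these points except the last ones has a higher one within distance $2\epsilon$, and so steps to such a point. The trajectories therefore follow the arcs and renew at their endpoints. They do not renew in between, because the marks are too dense for a door to occur. An arc may also prolong a trajectory that renews at $(x,s)$: we start it at $(x,s+3/5)$, keep the other arcs at distance at least $1$ from $(x,s)$, and allow the door point. Guiding has positive probability. This probability is bounded below in all our applications, where the lengths, slopes and mutual distances of the arcs are under uniform control.

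\subsection{Waiting time for a renewal}

\begin{Lemma}\label{lemma_tail}
Let $m\geq2$ and $s\in\Z$. For $i\leq k$, let $z_i$ be a deterministic point of height $s$. Let $u_i$ be an $\F_s$-measurable point, deterministic or in $\N$, with $t(u_i)\leq s$ and $|u_i-z_i|\leq m^2$. Outside an event of probability $O(m^{-\infty})$, the following hold.
\begin{itemize}
\item[(a)] The trajectory from $u_i$ passes level $s+m$. Its steps from heights at most $s+m$ have length at most $\sqrt m$ and explore only points within sup distance $m^3$ of $z_i$.
\item[(b)] Either two of the trajectories share a vertex of height at most $s+m$, or the trajectories renew jointly at some level in $(s,s+m]$.
\end{itemize}
\end{Lemma}

\begin{proof}
We may assume that $m$ is large. Set $\ell\coloneqq m^{1/(2kd(d+1))}$ and $J\coloneqq\lceil\ell^{d+1}\rceil$, and let $\Lambda$ be the union of the cubes of radius $m^3$ centered at the $z_i$. Call $\N$ \emph{good} if
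\begin{itemize}
\item $B^+(v,\ell)$ meets $\N$ for every $v\in\Lambda$, and
\item $\N\cap\Lambda$ contains no sequence of $J$ points with consecutive distances at most $\ell$ and with increasing heights lying in an interval of length $2\ell$.
\end{itemize}
The first condition fails with probability at most $Cm^{3d}e^{-c\ell^d}$. By the Mecke formula, the second fails with probability at most $Cm^{3d}(2\ell)^{d(J-1)}/(J-1)!$. Both bounds are $O(m^{-\infty})$. If $\N$ is good, a trajectory inside $\Lambda$ has at most $J$ points in each height interval of length $2\ell$. It thus travels at most $2m^2J=o(m^3)$ before passing level $s+m$. This proves (a).

For (b), set $\delta\coloneqq1/(2kJ)$. Call a level $h\in\delta\Z$ \emph{favorable} if, for each $i$, the front $v_i$ at level $h$ has height at least $h-\ell$ and the half-ball
\[U_i\coloneqq B^+\big(v_i,\,h+\delta-t(v_i)\big)\]
contains no point of $\N$ of height at most $h$. This is an event of $\F_h$. Suppose that $\N$ is good, and let $s'\in[s,s+m-1]$ be an integer. If the condition fails for $i$ at a level $h\in[s',s'+1)$, then $h<\tp(v_i)<h+\delta$. Different such levels give different points $v_i$, all with heights in $[s'-\ell,s'+1]$. Each trajectory therefore spoils at most $J$ of the $2kJ$ levels, and $[s',s'+1)$ contains a favorable level.

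Now condition on $\F_h$, where $h$ is the first favorable level of $[s',s'+1)$ when there is one. The process above $h$ is still Poisson. The caps $U_i\cap\{t>h\}$ have total volume at most $k\delta(2\ell+2)^n\leq C$. The $i$-th cap contains the ball of radius $\delta/4$ centered at $y_i^*\coloneqq(x(v_i),h+\delta/2)$. Require that the caps contain exactly $k$ points $y_1,\dots,y_k$, with $y_i\in B(y_i^*,\delta/4)$. Then each $\Psi(v_i)$ is one of these points. Hence either two trajectories share a vertex, or each $y_i$ is visited by exactly one trajectory. We add one more requirement, distinguishing two cases.
\begin{itemize}
\item If $|x(v_i)-x(v_l)|\leq4$ for some $i\neq l$, require that $B(y_i^*,10d)$ contains no further point above level $h$. The lower of $y_i,y_l$ then steps to another of the points $y_1,\dots,y_k$, so two trajectories share a vertex.
\item Otherwise, let $q_i\in\Z^n$ be nearest to $x(v_i)$. Guide each $y_i$ along the segment to $(q_i,s'+5/2)$ and then vertically to $(q_i,s'+3)$. The new points lie above the caps, and we obtain a joint renewal.
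\end{itemize}
This trial succeeds with conditional probability at least $c\delta^{dk}\geq cm^{-1/2}$, and its outcome is $\F_{s'+20d}$-measurable. Make one trial every $20d$ levels. The probability that $\N$ is good and all trials fail is at most $(1-cm^{-1/2})^{\lfloor m/(20d)\rfloor}=O(m^{-\infty})$.
\end{proof}

Under $\P_q$, let $X_j=(Z_j,\tau_j)\in\Z^\nu$, with $\nu\coloneqq nk+1$, be the successive joint renewals of the trajectories from the points $(q_i,0)$. We have $X_0=(q,0)$, and we set $X_j=\dagger$ when there is no $j$-th renewal. By the renewal property, $(X_j)$ is a Markov chain. By Lemma~\ref{lemma_tail}, it survives forever exactly when no two trajectories coalesce, and uniformly in $q$,
\begin{equation}\label{eq_step}
\P_q(X_1\neq\dagger,\ |X_1-X_0|>m)=O(m^{-\infty}).
\end{equation}
Applying the lemma to vertices of given trees and letting $m\to\infty$, we also see that almost surely
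\begin{equation}\label{eq_alltrees}
\text{any $k$ distinct trees have the form $T((q_i,t))$, $i\leq k$, with doors at the sites $(q_i,t)$.}
\end{equation}
Finally, for each $K\geq1$,
\begin{equation}\label{eq_kill}
\sep(q)\leq K\implies\P_q(X_1=\dagger)\geq c(K)>0.
\end{equation}
Indeed, suppose that $|q_i-q_l|\leq K$ and that $B^+((q_i,0),3dK)$ contains only door points of the configuration. Then the lower of the door points $i$ and $l$ steps to another door point.

\subsection{The independent process}

Let each of the $k$ trajectories now evolve in its own copy of $\N$, conditioned on its own door. Record the levels at which all of them renew, together with the sites, which need not be distinct. By the renewal property, the increments are i.i.d., with a law $\mu$ on $\Z^\nu$ that does not depend on $q$. Let $(S_j)$ be the random walk with step $\mu$ and $S_0=0$.

\begin{Lemma}\label{lemma_mu}
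The total variation distance between $\mu$ and the law of $X_1-X_0$ under $\P_q$ is $O(\sep(q)^{-\infty})$. The law $\mu$ has finite moments of all orders, its spatial coordinates are centered, and it charges every point of $\Z^{nk}\times\{2,3\}$.
\end{Lemma}

\begin{proof}
Let the $i$-th copy agree with $\N$ in the column $\{|x-q_i|<\sep(q)/2\}$, and sample it independently elsewhere. The copies are independent. Apply Lemma~\ref{lemma_tail} with $m=\lfloor(\sep(q)/4)^{1/3}\rfloor$. On the event it provides, each trajectory explores only its own column up to level $m$, and there is a joint renewal by that level. The first renewal is then the same in both processes, which proves the first claim. Letting $\sep(q)\to\infty$ in \eqref{eq_step} gives the moments. The symmetry $x\mapsto-x$ gives the centering, and guiding gives the support.
\end{proof}

The local limit theorem \cite[Theorem 22.1]{BR} applies to any step law on $\Z^\nu$ that has all moments and is not carried by a coset of a proper subgroup. It gives a nondegenerate centered Gaussian density $\varphi$ such that, for every $\alpha$,
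\begin{equation}\label{eq_llt}
\Big|\P(S_j=y)-j^{-\nu/2}\varphi\Big(\frac{y-\E S_j}{\sqrt j}\Big)\Big|\leq C_\alpha j^{-(\nu+1)/2}\Big(1+\frac{|y-\E S_j|}{\sqrt j}\Big)^{-\alpha}.
\end{equation}
In particular,
\begin{equation}\label{eq_rw}
\P(S_j=y)\leq C_\alpha j^{-\nu/2}\Big(1+\frac{|y-\E S_j|}{\sqrt j}\Big)^{-\alpha}
\quad\text{and}\quad d_{\mathrm{TV}}(S_j,S_j+y)\leq\frac{C|y|}{\sqrt j}.
\end{equation}

For $z=(x,t)\in\Z^d$, define the parabolic size and the kernel
\[\pn z\coloneqq1+|x|+|t|^{1/2},\qquad g(z)\coloneqq(1+|t|)^{1/2}\pn z^{-n-1}\leq\pn z^{-n}.\]
Up to constants, $g(\cdot,t)$ is the Cauchy density on $\R^n$ with scale $(1+|t|)^{1/2}$. Hence, for $s,t\geq0$,
\begin{equation}\label{eq_g}
\sum_xg(x,t)\leq C,\quad\sum_yg(y,s)g(x-y,t)\leq Cg(x,s+t),\quad g(z+z')\leq C(1+|z'|)^{n+2}g(z).
\end{equation}
Let $G^0(y,t)\coloneqq\sum_j\P(S_j=(y,t))$. Only indices $j\leq t$ contribute. If $\theta$ is the mean duration of a step, then $\sum_{1\leq j\leq t}j^{-\nu/2}(1+|t-\theta j|/\sqrt j)^{-\alpha/2}\leq Ct^{-nk/2}$ for large $\alpha$. Therefore the first bound of \eqref{eq_rw} gives $G^0(y,t)\leq Ct^{-nk/2}(1+|y|/\sqrt t)^{-\alpha/2}$ for $t\geq1$, and so
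\begin{equation}\label{eq_G0}
G^0(y,t)\leq C\prod_{i=1}^kg(y_i,t),\qquad t\geq0.
\end{equation}
Since $(1+\sep(y))^{-n-1}\leq\sum_{i<l}g(y_i-y_l,0)$ and $n\geq3$, we also get from \eqref{eq_g} that
\begin{equation}\label{eq_near}
\sum_{t\geq0}\sum_y(1+\sep(y))^{-n-1}\prod_ig(y_i-q_i,t)\leq C\sum_{i<l}\sum_{t\geq0}g(q_i-q_l,2t)\leq C\sep(q)^{-a}.
\end{equation}

Couple the steps of $X$ and $S$ optimally, one at a time, as long as $X$ is alive. A step at which they differ is a \emph{discrepancy}. The death of $X$ counts as one.

\begin{Proposition}\label{prop_coupling}
The probability that a discrepancy ever occurs is at most $C\sep(q)^{-a}$. Moreover, uniformly in $q$ and $j$,
\begin{equation}\label{eq_coupling}
\P_q\Big(X_j\neq\dagger,\ \max_{i\leq j}|X_i-X_0-S_i|>\lambda\Big)\leq j\,O(\lambda^{-\infty}).
\end{equation}
\end{Proposition}

\begin{proof}
The first claim follows by summing over the position of the first discrepancy, using Lemma~\ref{lemma_mu}, \eqref{eq_G0} and \eqref{eq_near}. Fix $K_0$ so that this probability is at most $1/2$ when $\sep(q)\geq K_0$. Together with \eqref{eq_kill}, this shows that from every state, with probability at least $c$, at most one more discrepancy occurs. The number of discrepancies thus has an exponential tail. On the event in \eqref{eq_coupling}, either there are more than $\sqrt\lambda$ discrepancies, or one of the first $j$ steps of $X$ or $S$ exceeds $\sqrt\lambda/2$. We conclude with \eqref{eq_step} and Lemma~\ref{lemma_mu}.
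\end{proof}

For each $k$, there are thus at least $k$ trees with positive probability. By ergodicity, there are almost surely infinitely many.

\section{Transition probabilities}\label{section_transition}

In this section, we show that interactions change the transition probabilities by at most a constant factor. Let $G(q,q',t)$ be the probability under $\P_q$ of a joint renewal at $(q',t)$.

\begin{Proposition}\label{prop_G}
\begin{itemize}
\item[(a)] For all $q,q'$ and $t\geq0$, we have $G(q,q',t)\leq C\prod_ig(q_i'-q_i,t)$.
\item[(b)] There is $K\geq K_0$ such that $G(q,q',t)\geq ct^{-nk/2}$ whenever $\sep(q)$, $\sep(q')$ and $t$ are at least $K$ and $|q'-q|\leq10\sqrt t$.
\end{itemize}
\end{Proposition}

\subsection{Upper bound}

The coupling \eqref{eq_coupling} locates $X_j$ only up to a small power of $j$. To reach the lattice scale, we apply it again to shorter and shorter final portions of the chain, losing each time a factor close to one.

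\begin{Lemma}\label{lemma_local}
For all $q$, $y$ and $j\geq1$, we have $\P_q(X_j=y)\leq Cj^{-\nu/2}$.
\end{Lemma}

\begin{proof}
Let $M(j,\rho)$ be the supremum of $\rho^{-\nu}\P_q(X_j\in Q)$ over all $q$ and all lattice cubes $Q$ of side $\rho$. We claim that for integers $\rho\geq2$ and $j\geq s\coloneqq\rho^{2\nu+6}$,
\begin{equation}\label{eq_recursion}
M(j,\rho)\leq(1+C\rho^{-1/2})M',\qquad\text{where}\quad M'\coloneqq M(j-s,\rho^2).
\end{equation}
Let $\mathsf m$ be the law of $X_{j-s}$ restricted to $\Z^\nu$. It gives mass at most $CM'\lambda^\nu$ to any cube of side $\lambda\geq\rho^2$. Let $Q^+$ be the cube $Q$ enlarged by $\lceil\sqrt\rho\rceil$ on each side. Coupling the last $s$ steps, we get
\[\P_q(X_j\in Q)\leq\E\big[\mathsf m(Q^+-S_s)\big]+\sum_w\mathsf m(w)\,\P_w\big(X_s\in Q,\ |X_s-w-S_s|>\sqrt\rho\big),\]
where $\P_w$ refers to the chain started from $w$.

In the sum, the states within distance $s^2$ of $Q$ contribute at most $CM's^{2\nu+1}O(\rho^{-\infty})$, by \eqref{eq_coupling}. From a state at distance between $2^is^2$ and $2^{i+1}s^2$, reaching $Q$ requires a step of size at least $2^is$. By \eqref{eq_step}, these states contribute at most $CM'(2^is^2)^\nu s\,O((2^is)^{-\infty})$. The whole sum is thus at most $CM'$.

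For the first term, let $U$ be an independent uniform point of $\{1,\dots,\rho^2\}^\nu$. For every $y$, we have $\E[\mathsf m(Q^+-y-U)]\leq|Q^+|M'$ and $\mathsf m(Q^+-y)\leq CM'\rho^{2\nu}$. The second bound of \eqref{eq_rw} gives
\[\E\big[\mathsf m(Q^+-S_s)\big]\leq|Q^+|M'+CM'\rho^{2\nu}\frac{\rho^2}{\sqrt s}\leq(1+C\rho^{-1/2})\rho^\nu M'.\]
This proves \eqref{eq_recursion}.

Now let $j$ be large. Iterate \eqref{eq_recursion} along $\rho=2,4,16,\dots$, stopping at the first $\rho$ with $\rho^{2\nu+6}>\sqrt j$. The product of the factors is bounded, and at most $2\sqrt j$ steps are used. Hence $M(j,2)\leq CM(j',\rho)$ for some $j'\geq j/2$. Since $\rho$ is now at least a fixed power of $j$, \eqref{eq_rw} and \eqref{eq_coupling} with $\lambda=\rho$ give $M(j',\rho)\leq Cj^{-\nu/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_G}(a)]
Set $\widehat X_i\coloneqq X_i-\E S_i$. By \eqref{eq_rw} and \eqref{eq_coupling}, uniformly in $q$ and $i\geq1$,
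\[\P_q\big(X_i\neq\dagger,\ |\widehat X_i-\widehat X_0|>\lambda\sqrt i\big)=O(\lambda^{-\infty}).\]
Let $\lambda\coloneqq|y-\E S_j|/\sqrt j$, assume $\lambda\geq1$, and set $j_l\coloneqq j-\lfloor2^{-l}j\rfloor$. If $X_j-X_0=y$, then $|\widehat X_{j_{l+1}}-\widehat X_{j_l}|\geq c\lambda\sqrt j\,2^{-l/4}$ for some $l\geq0$. Since $j_{l+1}-j_l\leq2^{-l}j$, this has probability at most $C_\alpha(\lambda2^{l/4})^{-\alpha}$. Applying Lemma~\ref{lemma_local} to the remaining steps, we find for $\alpha>2\nu$ that
\[\P_q(X_j-X_0=y)\leq C_\alpha\sum_{l\geq0}(\lambda2^{l/4})^{-\alpha}(2^{-l}j)^{-\nu/2}\leq C_\alpha\lambda^{-\alpha}j^{-\nu/2}.\]
So $X_j-X_0$ satisfies the first bound of \eqref{eq_rw}. We sum over $j$ as in the derivation of \eqref{eq_G0}.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Proposition \ref{prop_G}(b)]
Summing \eqref{eq_llt} over $|j-t/\theta|\leq\sqrt t$ gives $G^0(q'-q,t)\geq ct^{-nk/2}$ for large $t$. If $X_0+S$ visits $(q',t)$ and $X$ does not, a discrepancy has occurred. By Lemma~\ref{lemma_mu}, a discrepancy from the configuration $y$, with step $\zeta$ for $S$, has probability at most $C_\alpha(1+\sep(y))^{-n-1}|\zeta|^{-\alpha}$. Decompose according to the first discrepancy, and sum over $\zeta$ using \eqref{eq_g} and \eqref{eq_G0}. This gives
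\[G^0(q'-q,t)-G(q,q',t)\leq C\sum_{s=0}^t\sum_y(1+\sep(y))^{-n-1}\prod_ig(y_i-q_i,s)\,g(q'_i-y_i,t-s).\]
For $s\leq t/2$, bound each second kernel by $Ct^{-n/2}$ and use \eqref{eq_near}. For $s>t/2$, exchange the roles of the two kernels. The right-hand side is at most $CK^{-a}t^{-nk/2}$, and it remains to take $K$ large.
\end{proof}

\subsection{Creating and merging trajectories}

In each application the number of trajectories is bounded, and we fix one large $K$ that works for all of them. Call $q$ \emph{$R$-regular} if $|q|\leq3R$ and $\sep(q)\geq K$.

\begin{Lemma}\label{lemma_moves}
Let $R$ be a large integer and let $q$ be $R$-regular.
\begin{itemize}
\item[(a)] Fix $j\geq1$, and let $\xi=(x,t)\in\Z^d$ with $|x|\leq R$ and $R^2\leq t\leq2R^2$. With $\P_q$-probability at least $c$, there are $j$ vertices within sup distance $1$ of $\xi$ and within distance $r$ of each other, such that their trajectories and the $k$ initial ones renew jointly at level $3R^2$ in an $R$-regular configuration.
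\item[(b)] Fix $i\neq l$. With $\P_q$-probability at least $cR^{-a}$, trajectories $i$ and $l$ coalesce, and the resulting $k-1$ trajectories renew jointly at level $3R^2$ in an $R$-regular configuration.
\end{itemize}
\end{Lemma}

\begin{proof}
For (a), sum Proposition~\ref{prop_G}(b) over the final configuration. With probability at least $c$, there is a joint renewal at level $t$ in an $R$-regular configuration whose sites are at distance at least $(j+1)K$ from $x$. Guide these trajectories vertically for two units of height. At the same time, guide $j$ new ones from points very close to $(x,t+1/2)$ to the sites $(x+iKe_1,t+2)$, $1\leq i\leq j$. A second application of the proposition brings all of them to level $3R^2$.

For (b), take an even $t\in[R^2,2R^2]$ and an $R$-regular $y$ with $y_l=y_i+Ke_1$. Require a joint renewal at $(y,t)$. During the next two units of height, guide trajectory $l$ into trajectory $i$ and the others vertically. Then proceed to level $3R^2$ as before. These events are disjoint, there are at least $cR^{2+n(k-1)}$ of them, and each has probability at least $cR^{-nk}$. Since $a=n-2$, the result follows.
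\end{proof}

The events built in this proof are unions of joint renewals at level $3R^2$, intersected with events of $\F_{3R^2}$. By the renewal property, these two moves can be concatenated.

\section{Connection probabilities}\label{section_connection}

In this section, we prove the inequality for disjoint paths and put it in a form suited to moment computations. The \emph{cell} of $z\in\Z^d$ is $z+[0,1)^d$. A \emph{path} is a finite piece of the trajectory of a vertex, possibly reduced to one vertex.

\begin{Theorem}\label{thm_disjoint}
For all $z_1,w_1,\dots,z_k,w_k\in\Z^d$, the probability that there are $k$ edge-disjoint paths, the $i$-th going from the cell of $z_i$ to the cell of $w_i$, is at most
\[C\prod_{i=1}^kg(w_i-z_i)\leq C\prod_{i=1}^k\pn{w_i-z_i}^{2-D}.\]
\end{Theorem}

\subsection{Proof of Theorem \ref{thm_disjoint}}

\begin{proof}
Call the levels $t(z_i)$ and $t(w_i)$ \emph{marked}. At an unmarked integer level $s$, path $i$ is \emph{active} if $t(z_i)<s<t(w_i)$, and \emph{finished} if $t(w_i)<s$. Given $k$ paths as in the statement, call an unmarked level $s$ a \emph{cut} if the active paths renew jointly at level $s$ and no step of a finished path explores above $s$. All very low and very high levels are cuts.

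A \emph{block} is an interval $[\sigma,\sigma']$ between two consecutive cuts that contains a marked level. There are at most $2k$ blocks. The \emph{data} of a block are $\sigma$, $\sigma'$ and the configurations $q,q'$ of the active paths at these two levels. A path present in the block has an entry point, which is $(q_i,\sigma)$ or $z_i$, and an exit point, which is $(q_i',\sigma')$ or $w_i$. The \emph{size} $\rho$ of the data is the maximum of $\sigma'-\sigma$ and of the sup distances from entry points to the corresponding exit points.

Fix such data. Let $\mathcal B$ be the event that the trajectories from $(q,\sigma)$, together with some choice of initial and final vertices in the cells marked in $[\sigma,\sigma']$, form paths that are edge-disjoint up to level $\sigma'$ and have a block with these data. We claim that, given the doors at $(q,\sigma)$,
\begin{equation}\label{eq_block}
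\text{the probability of $\mathcal B$ is }O(\rho^{-\infty}).
\end{equation}

Let $\rho$ be large, $m\coloneqq\lfloor\rho^{1/4}\rfloor$ and $M\coloneqq20km$. There is an integer $s$ such that $[s-m,s+m+1]$ lies in $(\sigma,\sigma+M]$ and contains no marked level. Outside an event of probability $O(m^{-\infty})$, each of the cells contains at most $m$ points. For each of the at most $m^k$ choices of initial vertices, we apply Lemma~\ref{lemma_tail} in two ways. We apply (a), with parameter $M$, to each trajectory separately. We apply (b), with parameter $m$, to the trajectories that are active at $s$.

Suppose that all these conclusions hold and that $\mathcal B$ occurs. Steps have length at most $\sqrt M<m$, so the paths finished at $s$ explore nothing above $s$. If $\sigma'>\sigma+M$, the paths active at $s$ share no vertex of height at most $s+m$, since they would also share the next edge. They would then renew jointly in $(s,s+m]$, producing a cut inside the block. Hence $\sigma'\leq\sigma+M$, and (a) gives $\rho\leq4M^3$. This is false for large $\rho$, which proves \eqref{eq_block}.

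The event $\mathcal B$ is the intersection of the doors at $(q',\sigma')$ with an event depending only on $\N$ between levels $\sigma$ and $\sigma'$. In the gap between two successive blocks, the set of active paths is constant and these paths renew jointly at both ends. By the renewal property, a given list of data for all the blocks therefore occurs with probability at most
\[C_\alpha\prod_{\text{blocks }b}\rho_b^{-\alpha}\prod_{\text{gaps}}G(\cdot,\cdot,\cdot),\]
where each factor $G$ is the transition probability across the gap.

Fix the levels and sizes of the blocks, and apply Proposition~\ref{prop_G}(a). The sum over configurations is then bounded by a product over the paths. For path $i$, we obtain a convolution of kernels $g$ and of jumps of length at most $\rho_b$. The total duration of the kernels differs from $t(w_i-z_i)$ by at most $\sum_b\rho_b$. By \eqref{eq_g}, this convolution is at most $Cg(w_i-z_i)\prod_b\rho_b^{C}$. Given the sizes, there are at most $C\prod_b\rho_b^2$ choices of levels. Taking $\alpha$ large and summing over the sizes completes the proof.
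\end{proof}

\subsection{Several points in several trees}

Fix a constant $L\geq r+1$, and say that a tree \emph{visits} $z\in\Z^d$ if it has a vertex within sup distance $L$ of $z$. Following \cite{BKPS}, the \emph{spread} $\spr(Y)$ of a finite nonempty family $Y$ of sites is the minimum, over all abstract spanning trees on $Y$, of the product of $\pn{z-z'}$ over the edges $\{z,z'\}$. The next result is a tree-graph bound in the sense of \cite{AN}.

\begin{Proposition}\label{prop_spread}
Let $Y_1,\dots,Y_m$ be finite nonempty families of sites. The probability that there are distinct trees $T_1,\dots,T_m$, with $T_i$ visiting every site of $Y_i$, is at most $C\prod_i\spr(Y_i)^{-a}$. Here $C$ depends on $L$ and on the total number of sites.
\end{Proposition}

\begin{proof}
The function $\pn\cdot$ satisfies the triangle inequality, and $\{z:\pn z\leq\rho\}$ has at most $C\rho^D$ elements. Splitting into dyadic shells gives the usual estimate
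\begin{equation}\label{eq_conv}
\sum_w\pn{z-w}^{-\alpha}\pn{z'-w}^{-\alpha}\leq C\pn{z-z'}^{D-2\alpha}\qquad(D/2<\alpha<D).
\end{equation}
For $\alpha=n$, the exponent on the right is $-a$. If $\pn{z-u}\leq\pn{z'-u}$, we also have
\begin{equation}\label{eq_cherry}
\sum_w\pn{z-w}^{-n}\pn{z'-w}^{-n}\pn{w-u}^{-n}\leq C\pn{z-z'}^{-a}\pn{z-u}^{-n}.
\end{equation}
Indeed, the terms with $\pn{w-u}\geq\pn{z-u}/2$ are handled by \eqref{eq_conv}. The other terms sum to at most $C\pn{z-u}^{2-n}\pn{z'-u}^{-n}\leq C\pn{z-u}^{-n}\pn{z'-u}^{-a}$, and $\pn{z'-u}\geq\pn{z-z'}/2$.

In $T_i$, follow the trajectories of vertices near the sites of $Y_i$ until they have all coalesced. They form a rooted binary tree with $|Y_i|$ leaves, whose branches are paths, possibly trivial. All these paths, over all $i$, are edge-disjoint. Apply Theorem~\ref{thm_disjoint}, and sum over the shapes and over the cells of the internal nodes. The resulting bound is a product over $i$. In each factor, \eqref{eq_cherry} replaces two sibling leaves $z,z'$ and their parent by one of the two leaves, and produces the factor $C\pn{z-z'}^{-a}$. Repeat this, and sum over the root with \eqref{eq_conv}. The pairs $\{z,z'\}$ that appear form a spanning tree on $Y_i$, which gives the result.
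\end{proof}

\subsection{Summing over scales}

We will sum these bounds by power counting. Consider a finite set of \emph{labels}. Some of them, at least one, are \emph{roots} and have fixed positions in $\Z^d$. The others have free positions. Let $(Y_v)$ be finitely many nonempty sets of labels. For a partition $\pi$ of the labels, let $b_v(\pi)$ be the number of its classes that meet $Y_v$, and let $b_*(\pi)$ be the number of its classes that contain no root. Set
\[w(\pi)\coloneqq a\sum_v(b_v(\pi)-1)-Db_*(\pi).\]
The \emph{trivial} partition, with a single class, has $w=0$. Given the positions, join two labels when their positions satisfy $\pn{z-z'}\leq2^j$, and let $\pi_j$ be the partition into connected components. The partitions $(\pi_j)_{j\geq0}$ become coarser and are eventually trivial.

\begin{Lemma}\label{lemma_power}
The sum of $\prod_v\spr(Y_v)^{-a}$ over all free positions that give a prescribed sequence $(\pi_j)$ is at most $C\prod_j2^{-w(\pi_j)}$.
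\end{Lemma}

\begin{proof}
A spanning tree on $Y_v$ has at least $b_v(\pi_j)-1$ edges with $\pn{z-z'}>2^j$. Hence $\spr(Y_v)\geq c\prod_j2^{b_v(\pi_j)-1}$. To count the positions, identify all the roots and build a spanning tree of the labels, scale by scale. At scale $j\geq1$ we add $b_*(\pi_{j-1})-b_*(\pi_j)$ edges, each with at most $C2^{Dj}$ possible displacements. The tree has boundedly many possible shapes. Summing by parts, the number of positions is at most $C\prod_j2^{Db_*(\pi_j)}$.
\end{proof}

\section{Ubiquity in low dimensions}\label{section_low}

In this section, we prove the positive half of Theorem~\ref{thm_patterns}. We write $f(e)$ for $f(\{e\})=a|e|-D$.

\begin{Proposition}\label{prop_low}
If $\eta(A)\leq0$ for all $A\subset E$, then $H$ is almost surely ubiquitous.
\end{Proposition}

Call $H$ \emph{reduced} if $V_\partial$ and $E$ are nonempty, every interior vertex lies in an edge, and
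\[\eta(A)=\sum_{e\in A}f(e)-a|V_\circ(A)|\leq0\quad\text{for all }A\subset E,\qquad\eta(A)\leq-1\quad\text{if }\emptyset\neq A\neq E.\]
The merging of edges in the next proof is the \emph{coarsening} operation of \cite{HP}.

\begin{Lemma}\label{lemma_reduction}
It suffices to prove Proposition~\ref{prop_low} for reduced patterns.
\end{Lemma}

\begin{proof}
We use induction on $|E|$. Since there are infinitely many trees, the case $E=\emptyset$ is clear. For the same reason we may discard isolated interior vertices and add an isolated boundary vertex.

Suppose that some $A_0$ with $|A_0|\geq2$ satisfies $f(A_0)\leq\sum_{e\in A_0}f(e)$, and take $A_0$ minimal. By minimality, $f(A_0)$ is at most the sum of $f$ over any partition of $A_0$. Let $A\supset A_0$, and let $A_1,\dots,A_l$ be the classes that meet $A_0$ in an optimal partition of $A$. Counting vertices gives
\[f(A_1\cup\dots\cup A_l)\leq f(A_0)+\sum_{i=1}^l\big(f(A_i)-f(A_i\cap A_0)\big)\leq\sum_{i=1}^lf(A_i).\]
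So some optimal partition of $A$ keeps $A_0$ inside one class. It follows that the pattern obtained by replacing $A_0$ with the single edge $V(A_0)$ still satisfies the hypothesis. It is ubiquitous by induction, and its realizations are realizations of $H$.

Otherwise, partitions into singletons are always optimal. Suppose that $\eta(A)=0$ for some proper nonempty $A$. Consider the two patterns
\[(V_\partial,\,V_\circ(A),\,A)\quad\text{and}\quad(V_\partial\cup V_\circ(A),\,V_\circ\setminus V_\circ(A),\,E\setminus A).\]
The first satisfies the hypothesis. In the second, a set $A'\subset E\setminus A$ has weight $\eta(A\cup A')-\eta(A)\leq0$. Both are ubiquitous by induction, and realizing them in turn realizes $H$. In the remaining case, $H$ is reduced.
\end{proof}

\begin{Lemma}\label{lemma_second}
Let $H$ be reduced. There are $K,c>0$ such that, for every configuration $(q_v)_{v\in V_\partial}$ with $\sep(q)\geq K$,
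\[\P_q\big(\text{the trees }T((q_v,0))\text{ are distinct and $H$ is realized at them}\big)\geq c.\]
\end{Lemma}

\begin{proof}
Let $R\geq|q|$ be a large integer. Number the edges, and give the $i$-th edge $e$ the box
\[\Lambda_e\coloneqq\{(x,t)\in\Z^d:|x|\leq R,\ (3i-2)R^2\leq t\leq(3i-1)R^2\}.\]
Let $N_R$ be the number of $\xi\in\prod_e\Lambda_e$ for which there is a realization as in the statement, with $T_v$ visiting $\xi_e$ whenever $v\in e$.

We start with the first moment. Fix $\xi$. Apply Lemma~\ref{lemma_moves}(a) once for each edge $e$, creating near $\xi_e$ one trajectory with label $v$ for each $v\in e$. Next, merge trajectories with equal labels. This takes $\sum_e|e|-|V_\circ|$ applications of Lemma~\ref{lemma_moves}(b). The remaining trajectories never coalesce with probability at least $1/2$, by Proposition~\ref{prop_coupling}. Summing over $\xi$,
\begin{equation}\label{eq_first}
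\E_qN_R\geq cR^{D|E|-a(\sum_e|e|-|V_\circ|)}=cR^{-\eta(E)}.
\end{equation}

For the second moment, consider two tuples $\xi,\xi'$ with realizations $(T_v)$ and $(T'_v)$. Let $U$ be the set of interior vertices $v$ such that $T_v$ is also used in the second realization. There are boundedly many choices for $U$ and for the corresponding identifications, and we fix one. Apply Proposition~\ref{prop_spread} to the distinct trees involved. Then apply Lemma~\ref{lemma_power}, with roots at $(q_v,0)$ and free labels $\xi_e,\xi'_e$.

For $2^j\geq CR$, the partition $\pi_j$ is trivial. For $2^j\leq R$, no root shares a class with a free label. The free labels are then singletons, except for the pairs $\{\xi_e,\xi_e'\}$ with $e$ in some set $A_j$, which increases with $j$. Let $s_e$ be the number of trees required to visit both $\xi_e$ and $\xi'_e$. With no identification and no pair, the weight would be $2\eta(E)$. Each identification adds $a$, and each pair adds $D-as_e$. Thus
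\[w(\pi_j)=2\eta(E)+\chi(A_j),\qquad\text{where}\quad\chi(A)\coloneqq a|U|+\sum_{e\in A}(D-as_e).\]
We have $s_e\leq|e|-|e\cap(V_\circ\setminus U)|$, and each vertex of $V_\circ(A)\setminus U$ lies in an edge of $A$. Therefore
\[\chi(A)\geq a|U|+a|V_\circ(A)\setminus U|-\sum_{e\in A}f(e)\geq-\eta(A).\]
So $\chi\geq0$, and $\chi(A)\geq1$ unless $A\in\{\emptyset,E\}$.

An increasing sequence $(A_j)$ is determined by the number of indices it spends at each set. The sum of $\prod_j2^{-\chi(A_j)}$ over these sequences is therefore $O(1)$, unless $\chi(\emptyset)=\chi(E)=0$, in which case it is $O(\log R)$. In that case $U=\emptyset$ and
\[0=\chi(E)=\sum_e\big(D-a|e\cap V_\partial|\big)=-\sum_e\eta(\{e\}).\]
As $H$ is reduced, this forces $E=\{e\}$ and $a|e\cap V_\partial|=D$. For every other reduced pattern, $\E_qN_R^2\leq CR^{-2\eta(E)}$, and we conclude by \eqref{eq_first} and the Cauchy--Schwarz inequality.

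For the exceptional patterns, we have $\E_qN_R\geq c$ and $\E_qN_R^2\leq C\log R$, and we use many scales at once. If $R'\geq2R$, a root together with one site from each of the two boxes has spread at least $cRR'$. Applying Proposition~\ref{prop_spread} to the boundary trees of $e$ only, we get
\[\E_q[N_RN_{R'}]\leq C(RR')^{D-a|e\cap V_\partial|}=C.\]
Let $N\coloneqq\sum_{i=m}^{2m}N_{2^i}$, with $m$ large. Then $\E_qN\geq cm$ and $\E_qN^2\leq Cm^2$, so $\P_q(N>0)\geq c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_low}]
Let $H$ be reduced, let $q$ be any configuration, and let $\Omega$ be the event in Lemma~\ref{lemma_second}. Let $\mathcal H_j$ be generated by $X_0,\dots,X_j$ and by $\N$ below level $\tau_j$, where $\tau_j=\infty$ if $X_j=\dagger$. These $\sigma$-fields increase to the full one. The realizations built in the lemma can be required to use only vertices above the starting level, as this affects neither moment bound. Hence, by the renewal property, $\P_q(\Omega\mid\mathcal H_j)\geq c$ whenever $\sep(Z_j)\geq K$. By \eqref{eq_kill}, this happens infinitely often if the chain survives. L\'evy's zero-one law shows that $\Omega$ holds almost surely on survival. We conclude with \eqref{eq_alltrees} and Lemma~\ref{lemma_reduction}.
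\end{proof}

\section{Non-ubiquity in high dimensions}\label{section_high}

In this section, we prove the converse and deduce Theorems~\ref{thm_diameter} and \ref{thm_patterns}.

\begin{Proposition}\label{prop_high}
Suppose that $\eta(A)>0$ for some $A\subset E$, and let $q=(Re_1,2Re_1,\dots,|V_\partial|Re_1)$. As $R\to\infty$, with $\P_q$-probability tending to one, the trees $T((q_v,0))$ are distinct and $H$ is not realized at them.
\end{Proposition}

\begin{proof}
The trees are distinct with probability tending to one, by Proposition~\ref{prop_coupling}. Choose $A$ minimal with $\eta(A)>0$. Note that $|V_\partial|\geq2$, since otherwise the one-class partition gives $\eta(A)\leq a-D<0$. A realization provides sites $(\xi_e)_{e\in A}$ such that $T_v$ visits $\xi_e$ whenever $v\in e$. We bound its probability by Proposition~\ref{prop_spread} and Lemma~\ref{lemma_power}. The roots are the boundary vertices and the free labels are the edges of $A$. For $v\in V_\partial\cup V_\circ(A)$, the set $Y_v$ consists of the edges of $A$ containing $v$, together with the root $v$ if $v\in V_\partial$.

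If $2^j\leq cR$, no class of $\pi_j$ contains two roots. Consider the contribution of each class to $a\sum_vb_v-Db_*-a|V_\partial|$. A class $A'$ without a root contributes $f(A')$. A root alone contributes $0$. A class formed by a root $v$ and a nonempty set $A'$ of edges contributes $a|V(A')\setminus\{v\}|\geq f(A')$. Hence $w(\pi_j)\geq\eta(A)\geq1$.

If $2^j\geq2R$, all roots are in one class. Let $A_0$ be the set of edges in this class, and let $A_1,\dots,A_l$ be the other classes. Then
\begin{equation}\label{eq_large}
w(\pi_j)=\sum_{i=1}^lf(A_i)-a|V_\circ(A)\setminus V_\circ(A_0)|.
\end{equation}
Adding $A_1,\dots,A_l$ to an optimal partition of $A_0$ shows that $\eta(A)\leq\eta(A_0)+w(\pi_j)$. By minimality of $A$, we get $w(\pi_j)\geq1$ unless $\pi_j$ is trivial.

There are boundedly many intermediate indices $j$. The first index $J$ at which $\pi_J$ is trivial satisfies $J\geq\log_2R-C$, and at most $C(J+1)^C$ sequences have a given $J$. The probability of a realization is thus at most $C\sum_{J\geq\log_2R-C}(J+1)^C2^{-J}$, which tends to zero.
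\end{proof}

If the pattern is an ordinary tree, then $|V(A)|\geq|A|+1$ for nonempty $A$, so $f(A)\geq(a-4)|A|$. Partitions into singletons are then optimal, and
\begin{equation}\label{eq_tree}
\eta(A)=(a-4)|A|-a|V_\circ(A)|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_diameter}]
Let $H$ be a path with $m$ edges whose boundary consists of its two ends. By \eqref{eq_tree}, $\eta(E)=a-4m$. For proper $A$ we have $|V_\circ(A)|\geq|A|$, so $\eta(A)\leq0$. Proposition~\ref{prop_low} shows that the diameter is at most $\lceil a/4\rceil=\lfloor d/4\rfloor$. Apply Proposition~\ref{prop_high} simultaneously to all $m<a/4$. With positive probability, some two trees are at distance at least $\lceil a/4\rceil$. By ergodicity, this holds almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_patterns}]
The criterion follows from Propositions~\ref{prop_low} and \ref{prop_high} and ergodicity. Each partition $\pi$ in \eqref{eq_eta} gives a value $ay-4|\pi|$, with $y$ independent of $d$. If this value is positive, it stays positive when $d$ increases. So it is enough to find a pattern that is ubiquitous in dimension $d$ but not in dimension $d+1$.

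A single edge made of $k$ boundary vertices is ubiquitous if and only if $ak\leq D$. Taking $k=4,3,2$ settles $d=4,5,7$ respectively. For $d=6$, take the edges $\{b_1,b_2,v\}$, $\{v,b_3,v'\}$ and $\{v',b_4,b_5\}$, where only $v$ and $v'$ are interior. In dimension $6$ each edge has $f(e)=2$, and partitions into singletons give $\eta(A)\leq0$ for all $A$. In dimension $7$ we have $f(A)\geq4|A|$ for nonempty $A$, and $\eta(E)=4$.

For $d\geq8$, set $\beta\coloneqq4/(a-4)$. Take a path of $m$ interior vertices, and attach $\lfloor i\beta\rfloor-\lfloor(i-1)\beta\rfloor$ boundary leaves to the $i$-th one. By \eqref{eq_tree}, the criterion reads $|A|\leq(1+\beta)|V_\circ(A)|$. It holds, because $l$ consecutive interior vertices span $l-1$ edges and carry fewer than $l\beta+1$ leaves. In dimension $d+1$, the number $\beta$ in the criterion is replaced by $4/(a-3)<\beta$. Since $|E|=m-1+\lfloor m\beta\rfloor$, the criterion then fails for large $m$.
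\end{proof}

\section{Indistinguishability of the trees}\label{section_indist}

In this section, we show that any two events of positive probability can be seen from distant points of a single tree. For an event $\Theta$ and $v\in\Z^d$, write $\Theta_v\coloneqq\{\N-v\in\Theta\}$. Set
\[\Lambda_R\coloneqq\{(x,-R^2):x\in\Z^n,\ |x|\leq R\},\qquad\mathcal C_v\coloneqq\Door(0)\cap\Door(v)\cap\{T(v)=T(0)\}.\]

\begin{Proposition}\label{prop_mixing}
For all events $\Omega,\Theta\subset\Door(0)$,
\[\liminf_{R\to\infty}R^{-2}\sum_{v\in\Lambda_R}\P(\Omega\cap\Theta_v\cap\mathcal C_v)\geq c\,\P(\Omega)\P(\Theta).\]
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop_spread},
\[\sum_{v,v'\in\Lambda_R}\P(\mathcal C_v\cap\mathcal C_{v'})\leq C\sum_{v,v'\in\Lambda_R}R^{-a}\pn{v-v'}^{-a}\leq CR^4,\]
and the same holds for $-\Lambda_R$. By the Cauchy--Schwarz inequality and stationarity, every event $\Xi$ satisfies
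\begin{equation}\label{eq_CS}
\sum_{v\in\Lambda_R}\P\big(\mathcal C_v\cap(\Xi\cup\Xi_v)\big)\leq CR^2\sqrt{\P(\Xi)}.
\end{equation}
By approximation, we may thus assume that $\Omega$ and $\Theta$ are \emph{local}, that is, determined by $\N$ in a bounded set.

The trajectory from $0$ almost surely renews above the set that determines $\Omega$. From there, it renews at any given level far enough above with probability at least $c$, by Proposition~\ref{prop_G}(b). Fix such a high level $s$, and require in addition that the trajectory explores only a large cube until it renews at level $s$. We obtain an event $\Omega'\subset\Omega$ with $\P(\Omega')\geq c\P(\Omega)$, determined by $\N$ in some cube $Q$. It is a finite union of renewals at level $s$, intersected with events of $\F_s$. Define $\Theta'\subset\Theta$ in the same way, with its own level.

For $v\in\Lambda_R$, let $\Gamma(v)$ be the event that $\Theta'_v$ occurs, that the trajectory from $v$ renews at some $(y,s)$ with $R\leq|y|\leq2R$, and that it explores no point of $Q$ before this renewal. The first two conditions hold with probability at least $c\P(\Theta)$, by Proposition~\ref{prop_G}(b). The third fails with probability $o(1)$, uniformly in $v$. Indeed, almost surely only finitely many vertices have a step that explores $Q$. By Theorem~\ref{thm_disjoint}, the trajectory through the door at $v$ enters any fixed cube with probability $O(R^{-n})$.

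For large $R$, the event $\Gamma(v)$ depends only on $\N\setminus Q$, so it is independent of $\Omega'$. On $\Omega'\cap\Gamma(v)$, the two trajectories renew jointly at level $s$ in an $R$-regular configuration. By the renewal property and Lemma~\ref{lemma_moves}(b), they then coalesce with probability at least $cR^{-a}$. Since $|\Lambda_R|R^{-a}\geq R^2$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_indist}]
Let $\Omega$ be the event that $\Door(0)$ occurs and $T(0)$ has the property, and let $\Theta\coloneqq\Door(0)\setminus\Omega$. Then $\Omega\cap\Theta_v\cap\mathcal C_v$ is empty, so $\P(\Omega)\P(\Theta)=0$. We conclude by \eqref{eq_alltrees} and stationarity.
\end{proof}

We record two more consequences for later use. The \emph{descendants} of a vertex are the vertices whose trajectory passes through it.

\begin{Lemma}\label{lemma_past}
Almost surely, every tree has vertices $(x,t)$ with $|x|\leq2\sqrt{|t|}$ at arbitrarily low heights $t$, and every vertex has finitely many descendants.
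\end{Lemma}

\begin{proof}
Fix $R_0$. Let $\Omega$ be the event that $\Door(0)$ occurs but no $\mathcal C_v$ with $v\in\bigcup_{R\geq R_0}\Lambda_R$ does. Proposition~\ref{prop_mixing} with $\Theta=\Door(0)$ gives $\P(\Omega)=0$. Together with \eqref{eq_alltrees}, this proves the first claim.

Let $\mathcal I$ be the set of vertices with infinitely many descendants. It is stable under $\Psi$. Degrees are finite, so each of its vertices has at least one preimage in $\mathcal I$. By the mass transport principle the mean number of such preimages is one, so there is exactly one. Hence $\mathcal I$ meets each tree in at most one bi-infinite path. If $\mathcal I$ is nonempty with positive probability, then $\Omega=\Theta=\Door(0)\cap\{\Psi(0)\in\mathcal I\}$ has positive probability, because every trajectory renews. On $\Omega\cap\Theta_v\cap\mathcal C_v$, the trajectory from $v$ passes through $\Psi(0)$. By Theorem~\ref{thm_disjoint}, these events have total probability $O(1)$ over $v\in\Lambda_R$. This contradicts Proposition~\ref{prop_mixing}.
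\end{proof}

\section{Rigidity of the component graph}\label{section_rigid}

In this section, we assume $d\geq8$, so that $a\geq5$, and we prove Theorem~\ref{thm_rigid}. For a finite set $\mathcal S$ of trees, define
\[\mathcal S_0\coloneqq\mathcal S,\qquad\mathcal S_{j+1}\coloneqq\mathcal S_j\cup\{\text{trees with at least six neighbors in }\mathcal S_j\}.\]
We say that $\mathcal S$ \emph{generates} $\G$ if every tree belongs to some $\mathcal S_j$. We first show that the sets $\mathcal S_j$ are finite and that generating sets exist. The edge counts of the $\mathcal S_j$ are then isomorphism invariants, which detect the loss of a single remote contact.

\begin{Lemma}\label{lemma_finite}
Almost surely, any two distinct trees visit only finitely many common sites, and any six distinct trees have finitely many common neighbors.
\end{Lemma}

\begin{proof}
Fix roots at arbitrary sites visited by the given trees. As in the proof of Proposition~\ref{prop_high}, the expected number of tuples of contact sites is finite, provided that \eqref{eq_large} is at least $1$ for each nontrivial partition. For a single edge between two boundary vertices, it equals $a-4\geq1$. For a star with six boundary leaves and an interior center, it is at least $a-4$ if $A_0\neq\emptyset$, and at least $6(a-4)-a\geq1$ if $A_0=\emptyset$. Each site is visited by finitely many trees, so the result follows.
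\end{proof}

\subsection{A finite generating set}

\begin{Proposition}\label{prop_generation}
Almost surely, some finite set of trees generates $\G$.
\end{Proposition}

\begin{proof}
Consider the region
\[\mathcal K\coloneqq\{(x,t):t\leq-1,\ \|x\|_2\leq|t|^{2/3}\}.\]
Every tree meets $\mathcal K$, by Lemma~\ref{lemma_past}. Call $z\in\mathcal K$ \emph{supported} if six distinct neighbors of $T(z)$ meet $\mathcal K$, where the contacts and the vertices in $\mathcal K$ are all at heights at least $t(z)+1$. This depends only on $\N$ above $z$. We will show that, for deterministic $z\in\mathcal K$ with $h\coloneqq|t(z)|$,
\begin{equation}\label{eq_supported}
\P(z\text{ is not supported})=O(h^{-\infty}).
\end{equation}
By the Mecke formula, there is then almost surely an $h_0$ such that all vertices of $\mathcal K$ below height $-h_0$ are supported. Let $\mathcal S$ be the finite set of trees meeting $\mathcal K\cap\{t\geq-h_0\}$. By induction, every tree meeting $\mathcal K\cap\{t\geq-h_0-j\}$ lies in $\mathcal S_j$, so $\mathcal S$ generates $\G$.

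To prove \eqref{eq_supported}, fix an integer $l$ and set $M\coloneqq l(l+6)$. Let $h$ be large and $\rho\coloneqq\lfloor h^{1/200}\rfloor$. We first produce $M$ well separated trajectories that start next to the trajectory from $z$. Split the heights above $\lceil t(z)\rceil$ into windows of length $\rho^4$, and consider the first $\rho$ windows. By Lemma~\ref{lemma_tail} and \eqref{eq_step}, outside an event of probability $O(\rho^{-\infty})$, the trajectory from $z$ first renews within distance $\rho$ of $z$, and its next $\rho^5$ renewal increments have size at most $\rho$. It then renews within the first $\rho$ levels of each window.

At the first such renewal of each window, we make the following attempt. Guide the trajectory vertically, and create $M$ new trajectories that start within distance $r$ of it, at heights at least $t(z)+1$. Guide them so that all $M+1$ trajectories renew with separation at least $K$. Then require a joint renewal at the last integer level of the window, with separation at least $\rho$ and displacements at most $\rho^2$. By Proposition~\ref{prop_G}(b), each attempt succeeds with conditional probability at least $c$. Hence, outside an event of probability $O(\rho^{-\infty})$, some attempt succeeds, and it ends at sites within Euclidean distance $\rho^7$ of $z$.

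Condition on the joint renewal that ends the first successful attempt, and consider two bad events for the $M$ new trajectories:
\begin{itemize}
\item[(i)] some $l+1$ of them lie in the same tree;
\item[(ii)] some $l$ of them lie in distinct trees, and none of these $l$ meets $\mathcal K$ after this renewal.
\end{itemize}
If neither occurs, the new trajectories occupy at least $l+6$ trees. At least seven of these trees are reached by a new trajectory that meets $\mathcal K$, and at least six of them differ from $T(z)$. So $z$ is supported. Event (i) has probability at most $C\rho^{-al}$, by Proposition~\ref{prop_spread}.

For (ii), let $u$ be a Euclidean unit vector with $x(z)=\|x(z)\|_2u$. For large $h$,
\begin{equation}\label{eq_inward}
|z'-z|\leq h^{1/10}\ \text{ and }\ (x(z')-x(z))\cdot u\leq-2\implies z'\in\mathcal K.
\end{equation}
This is clear if $\|x(z)\|_2\leq h^{2/3}/2$. Otherwise, expanding the square gives $\|x(z')\|_2\leq\|x(z)\|_2-1$, while $|t(z')|^{2/3}\geq h^{2/3}-1$.

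Fix $l$ of the trajectories. At the cost of a constant factor we may forget the other doors, and we couple these $l$ trajectories with the independent process. In that process, the renewal sites of one trajectory, projected on $u$, form a symmetric random walk. Its moments are bounded and its variance is bounded below, uniformly in $u$. By the reflection principle and the Berry--Esseen bound, its displacement stays above $-3\rho^7$ for $\rho^{16}$ steps with probability at most $C/\rho$. The $l$ walks are independent, so all of them do this with probability at most $C\rho^{-l}$.

Outside a further event of probability $O(\rho^{-\infty})$, all individual and joint renewal increments up to the $\rho^{16}$-th joint renewal have size at most $\rho$. By \eqref{eq_coupling}, we may also assume that, if the true chain survives, it is within $\rho$ of the independent one up to that step. Then one of the true trajectories renews with a displacement at most $-2\rho^7$ in the direction $u$, at distance at most $2\rho^{17}$ from $z$. Its door point lies in $\mathcal K$, by \eqref{eq_inward}. Thus (ii) has probability at most $C\rho^{-l}$. Since $l$ is arbitrary, \eqref{eq_supported} follows.
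\end{proof}

\subsection{Deleting a remote contact}

Let $W$ be a tree, and let $F\subset W$ be a finite set that contains the descendants of each of its elements. Removing $F$ from $\N$ does not change the step of any other vertex. The trees stay the same, except that $W$ becomes $W\setminus F$. The component graph can thus only lose edges incident to $W$.

\begin{Lemma}\label{lemma_deletion}
Let $u_1=0,u_2,\dots,u_m\in\Z^d$, and let $\Omega\subset\bigcap_i\Door(u_i)$ have positive probability. With positive probability, $\N\in\Omega$ and there are $W$ and $F$ as above such that:
\begin{itemize}
\item[(a)] $W$ is adjacent to $T(0)$, but $W\setminus F$ is not;
\item[(b)] $W$ is none of the $T(u_i)$, and it is adjacent to none of them other than $T(0)$;
\item[(c)] $\N\setminus F\in\Omega$.
\end{itemize}
\end{Lemma}

\begin{proof}
By Theorem~\ref{thm_diameter}, $T(0)$ has a neighbor $W$. By Lemmas~\ref{lemma_past} and \ref{lemma_finite}, the vertices of $W$ within distance $r$ of $T(0)$, together with their descendants, form a finite set. Let $\Theta$ be the event that $\Door(0)$ occurs and (a) holds for some $W$ and some $F\subset Q\coloneqq[-L,L]^d$. Then $\P(\Theta)>0$ for large $L$. By Proposition~\ref{prop_mixing}, there is $c_0>0$ such that, for large $R$,
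\[\sum_{v\in\Lambda_R}\P(\Omega\cap\Theta_v\cap\mathcal C_v)\geq c_0R^2.\]
On each of these events, we get $W$ and $F\subset v+Q$ that satisfy (a), and $W$ visits $v$. It remains to show that the failures of (b) and (c) contribute $o(R^2)$ to the sum.

If (b) fails, then $W$ is equal or adjacent to some $T(u_i)\neq T(0)$. By Proposition~\ref{prop_spread} and \eqref{eq_conv}, this has probability at most
\[CR^{-a}\sum_i\Big(R^{-a}+\sum_\xi\pn{v-\xi}^{-a}\pn{u_i-\xi}^{-a}\Big)\leq CR^{-a}R^{4-a}.\]
The sum over $v$ is $O(R^{6-a})=o(R^2)$.

For (c), fix $\epsilon>0$. Choose a local event $\widetilde\Omega$ such that $\Xi\coloneqq\Omega\triangle\widetilde\Omega$ has probability at most $\epsilon$. For large $R$, removing $F$ does not affect $\widetilde\Omega$. So if (c) fails, then $\N$ or $\N\setminus F$ belongs to $\Xi$. Both belong to $\mathcal C_v$, because $F$ is disjoint from $T(0)$. By the multivariate Mecke formula,
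\[\E\sum_{F'\subset\N\cap(v+Q)}\mathbf 1\{\N\setminus F'\in\Xi\cap\mathcal C_v\}=e^{(2L)^d}\,\P(\Xi\cap\mathcal C_v).\]
By \eqref{eq_CS}, the failures of (c) contribute at most $Ce^{(2L)^d}\sqrt\epsilon\,R^2$. Since $\epsilon$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm_rigid}}

\begin{proof}
Let $\mathsf e_j(\mathcal S)$ be the number of edges of $\G$ inside $\mathcal S_j$. For $T\in\mathcal S$, let $\mathsf d_j(\mathcal S,T)$ be the number of neighbors of $T$ in $\mathcal S_j$. Both are finite, by Lemma~\ref{lemma_finite}.

Consider a deletion as in Lemma~\ref{lemma_deletion}, and a generating set $\mathcal S\subset\{T(u_1),\dots,T(u_m)\}$ that contains $T(0)$. Let $j\geq1$ be the first index with $W\in\mathcal S_j$ before the deletion. Only edges at $W$ are lost. So for $i<j$, the deletion changes neither $\mathcal S_i$ nor the edges inside it, and $\mathcal S_j$ can lose only $W$. By (a) and (b), we obtain the following.
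\begin{itemize}
\item[($*$)] The index $j$ is the first at which $\mathsf e_j(\mathcal S)$ changes. At this index, $\mathsf d_j(\mathcal S,T(0))$ drops by one, and $\mathsf d_j(\mathcal S,T)$ is unchanged for every other $T\in\mathcal S$.
\end{itemize}

Suppose that $\G$ is isomorphic to a fixed graph with positive probability. This graph has countably many finite sets of vertices. By Proposition~\ref{prop_generation}, \eqref{eq_alltrees} and stationarity, there are thus sites $u_1=0,\dots,u_m$ and a deterministic sequence $(k_j)$ such that the following event $\Omega$ has positive probability: the doors at the $u_i$ occur, $\mathcal S=\{T(u_1),\dots,T(u_m)\}$ generates $\G$, and $\mathsf e_j(\mathcal S)=k_j$ for all $j$. Lemma~\ref{lemma_deletion} gives a deletion that preserves $\Omega$, which contradicts ($*$).

Suppose now that, with positive probability, an automorphism $\phi$ maps some tree $T$ to a tree $T'\neq T$. Choose a generating set $\mathcal S$ containing $T$ and $\phi^{-1}(T)$. Then $\mathcal S'\coloneqq\phi(\mathcal S)$ is a generating set containing $T$ and $T'$, and
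\begin{equation}\label{eq_auto}
\mathsf e_j(\mathcal S)=\mathsf e_j(\mathcal S'),\qquad\mathsf d_j(\mathcal S,T)=\mathsf d_j(\mathcal S',T')\qquad\text{for all }j.
\end{equation}
As before, there is an event $\Omega$ of positive probability on which these properties hold with $T=T(0)$, and with the trees of $\mathcal S$ and $\mathcal S'$ specified by deterministic doors. Take a deletion that preserves $\Omega$, so that \eqref{eq_auto} holds both before and after it. The first index $j$ at which the edge count changes is then the same for $\mathcal S$ and $\mathcal S'$. By ($*$), $\mathsf d_j(\mathcal S,T)$ drops by one while $\mathsf d_j(\mathcal S',T')$ does not change. This contradicts \eqref{eq_auto}.
\end{proof}

\end{document}
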